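\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\cores}{\operatorname{cor}}

\newtheorem{thm}{Theorem}
\newtheorem{quest}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim*}{Claim}

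\begin{document}

\title[Cubics, Rational Surfaces, and Zero-Cycles]{A Finitary Hasse Principle for Cubics, Rational Surfaces, and Zero-Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
Over any subfield of $\Qb$ with finitely generated Galois group, we prove the Hasse principle for genus one curves of period $2^a3^b$, geometrically rational surfaces, smooth cubic hypersurfaces, and smooth intersections of two quadrics. We prove it for zero-cycles of degree one on all rationally connected varieties and all superelliptic curves. In particular, a question of Bourgain and Larsen has an affirmative answer for every plane cubic over every number field.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth plane cubic over a number field $E$, with a point over every completion $E_v$. There may be no point of $X(\Qb)$ fixed by all of $G_E:=\Gal(\Qb/E)$. One can still ask whether any finitely many elements of $G_E$ have a common fixed point on $X$.

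Call a field $K\subset\Qb$ \emph{finitary} if $G_K$ is topologically finitely generated. Bourgain and Larsen \cite{BL} proved that a diagonal curve $ax^n+by^n+cz^n=0$ over $\Q$ with points everywhere locally has infinitely many points over every finitary field. They asked whether the same holds for every non-singular curve over a number field. For a Haar-random choice of generators of $G_K$ it does, by a theorem of Jarden \cite[Chapter~18]{FJ}; the difficulty is to treat every choice.

Related work has concentrated on curves which already have a point. Junker and Koenigsmann \cite{JK} conjectured that such a curve has infinitely many. Im and Larsen proved this for split hyperelliptic curves \cite{IL1}, and recently for all elliptic curves \cite{IL2}. We know of no published result beyond \cite{BL} which produces the first point on a curve of positive genus over every finitary field.

All varieties below are geometrically integral. We prove:

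\begin{thm}
\label{Points}
Let $X$ be a smooth projective variety over a number field $E$, of one of the following kinds:
\begin{enumerate}
\item[(a)] a curve of genus one whose period has the form $2^a3^b$;
\item[(b)] a geometrically rational surface;
\item[(c)] a cubic hypersurface or a complete intersection of two quadrics, of positive dimension.
\end{enumerate}
Then the following are equivalent:
\begin{enumerate}
\item $X(E_v)\neq\emptyset$ for every place $v$ of $E$.
\item $X(K)\neq\emptyset$ for every finitary $K\supset E$.
\item $X(K)$ is Zariski dense for every finitary $K\supset E$.
\end{enumerate}
\end{thm}

Case (a) includes all plane cubics and all genus one curves $y^2=f(x)$. There is no hypothesis on the rank or the Tate-Shafarevich group of the Jacobian over $E$. For zero-cycles we can go much further.

\begin{thm}
\label{Cycles}
Let $X$ be a smooth projective variety over a number field $E$ which is either
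\begin{enumerate}
\item[(a)] a curve with a morphism to $\PP^1_E$ which becomes an abelian Galois cover over $\Qb$, or
\item[(b)] rationally connected.
\end{enumerate}
Then $X$ has a zero-cycle of degree one over every $E_v$ if and only if it has one over every finitary $K\supset E$.
\end{thm}

Case (a) includes every curve $y^n=f(x)$, whatever the Galois group of $f$, and case (b) includes all Fano varieties. Both theorems are proved in a stronger form, in which $X$ is defined over $K$ and the local conditions are imposed only at the places of $K$. We do not settle the question of \cite{BL} in full. In genus one the primes $p\ge5$ escape our method. For the curves of higher genus in Theorem~\ref{Cycles} we obtain points only when $G_K$ is pro-$p$ (Corollary~\ref{pro-p}).

For a place $w$ of $K$, let $K_w\subset \Qb$ be the fixed field of a decomposition group at $w$. For an abelian variety $A$ over $K$, put
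$$\Sha(K,A):=\ker\Bigl(H^1(K,A)\to\prod_w H^1(K_w,A)\Bigr).$$
We say that $A$ has \emph{type $p$} if $A_{\Qb}$ is an isogeny factor of a product of Jacobians of abelian covers of $\PP^1$ of $p$-power degree. Theorems~\ref{Points} and~\ref{Cycles} are deduced from the following vanishing theorem.

\begin{thm}
\label{Vanishing}
If $K$ is finitary and $A/K$ has type $p$, then $\Sha(K,A)[p^\infty]=0$.
\end{thm}

The key observation is that $\Sha(K,A)$ is divisible when $K$ is finitary. Its vanishing can therefore be checked after an isogeny and an arbitrary finite extension of $K$. In particular we may assume that all branch points are rational. This is how we avoid the unsolved problem of controlling a multiplicative function on the values of an irreducible polynomial. (Divisibility also plays a role in the construction of solvable points by \c{C}iperiani and Wiles \cite{CW}.) After this reduction, descent leads to linear forms, for which we prove:

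\begin{thm}
\label{Linear}
Let $F$ be a number field and $G\supset (F^\times)^n$ a subgroup of finite index in $F^\times$. Let $\ell_1,\ldots,\ell_r$ be pairwise non-proportional linear forms in two variables over $F$. Suppose that for each place $v$ we are given $z_v\in F_v^2$ with $\ell_i(z_v)\in (F_v^\times)^n$ for all $i$. Then there exists $z\in F^2$ with $\ell_i(z)\in G$ for all $i$. At any finite set of places $v$, the image of $z$ in $\PP^1(F_v)$ can be taken arbitrarily close to that of $z_v$.
\end{thm}

For $F=\Q$ and $r=3$, the existence statement is the case of \cite[Theorem~3]{BL} that is applied there to diagonal curves. We follow the outline of that proof, with Gowers norms in place of the circle method.

\section{Gowers Norms and Multiplicative Functions on Number Fields}

In this section we prove Theorem~\ref{Linear}. Let $\OO$ be the ring of integers of $F$, and identify it with $\Z^D$ by choosing a basis. Let $\chi\colon F^\times\to\mu_n$ be a homomorphism, extended by $\chi(0)=0$.

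We call $\chi$ \emph{aperiodic} if, for each fixed $m\ge1$, the sum of $\chi$ over the intersection of a coset of $m\OO$ with a box in $[-N,N]^D$ is $o(N^D)$, uniformly in the box. We call $\chi$ \emph{factorizable} if $\chi(a)=\prod_v\rho_v(a)$ for all $a\in F^\times$, where the $\rho_v\colon F_v^\times\to\mu_n$ are homomorphisms, almost all unramified, such that
$$\sum_{v\nmid\infty,\ \rho_v\neq1}\frac1{\Nm v}<\infty .$$

Our analytic input is the following theorem of Sun \cite{Sun}, which extends work of Frantzikinakis and Host \cite{FH} to number fields.

\begin{thm}[Sun]
\label{Sun}
If $\chi$ is aperiodic, then for every $s\ge2$ the Gowers norm $\Vert\chi\Vert_{U^s([1,N]^D)}$ tends to $0$ as $N\to\infty$.
\end{thm}

\begin{lem}
\label{counting}
Let $\ell_1,\ldots,\ell_r$ have coefficients in $\OO$, and suppose that no two of these forms and the two coordinate functions are proportional. Let $\chi_1,\ldots,\chi_r$ be characters as above, at least one of them aperiodic. Then, uniformly for $\Omega',\Omega''\subset\OO\cap[-N,N]^D$,
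$$\sum_{z\in\Omega'\times\Omega''}\ \prod_{i=1}^r\chi_i(\ell_i(z))=o(N^{2D}).$$
\end{lem}

\begin{proof}
All the values $\ell_i(z)$ lie in a box $B=[-CN,CN]^D$. Choose a prime $q\asymp N$ which is much larger than $CN$, and regard the sum as one over $(\OO/q\OO)^2$. The summand is a product of $r+2$ bounded functions of linear forms, and the pairwise determinants of these forms are invertible modulo $q$. The generalized von Neumann inequality (that is, repeated Cauchy-Schwarz) bounds the sum by
$$q^{2D}\min_i\Vert\chi_i1_B\Vert_{U^{r+1}(\OO/q\OO)}.$$
Apart from a negligible set, $B$ is the union of its $2^D$ orthants. Theorem~\ref{Sun} applies to each orthant after changing the signs of the basis vectors.
\end{proof}

For a finite set $S$ of places containing the infinite ones, write $F_S:=\prod_{v\in S}F_v$ and $\OO^S:=\prod_{v\notin S}\OO_v$. We give $\OO^S$ its Haar probability measure. The next lemma is known from the theory of Bost-Connes systems (see \cite{Ne}), and we recall the argument.

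\begin{lem}
\label{ergodic}
A bounded measurable function $\phi$ on the adele ring $\A_F$ which is invariant under multiplication by $F^\times$ is constant almost everywhere.
\end{lem}

\begin{proof}
For $y\in F_S$ put $\psi(y):=\int_{\OO^S}\phi(y,z)\,dz$. By martingale convergence, it suffices to show that $\psi$ is constant for every $S$. For this it suffices to show that $\psi(uy)=\psi(y)$ almost everywhere, for each $u\in F_S^\times$.

Let $V$ be a compact neighborhood of $u$. By Hecke's equidistribution theorem for prime ideals \cite[Chapter~XV]{La}, there are distinct primes $\p_k,\q_k\notin S$ with $\sum_k 1/\Nm\p_k=\infty$, and elements $b_k\in F^\times\cap V$ whose divisors outside $S$ are $\q_k-\p_k$. Indeed, for each large $j$ there are $\gg2^j/j$ disjoint such pairs of norm $\asymp2^j$. Multiplication by $b_k$ takes
$$A_k:=\{z\in\OO^S\mid \p_k\,\Vert\, z,\ \q_k\nmid z\}\quad\text{onto}\quad B_k:=\{z\in\OO^S\mid \q_k\,\Vert\, z,\ \p_k\nmid z\}.$$
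So the mean of $\phi(y,\cdot)$ on $A_k$ equals the mean of $\phi(b_ky,\cdot)$ on $B_k$.

Integrate this identity against $h\in C_c(F_S)$. Replacing $b_k$ by $u$ introduces an error which tends to $0$ as $V$ shrinks, uniformly in $k$. Now average over $k\le m$ with weights $1/\Nm\p_k$. The $A_k$ are independent, as are the $B_k$, and all have measure $\asymp1/\Nm\p_k$. Hence the weighted averages of their normalized indicator functions tend to $1$ in $L^2$ as $m\to\infty$. Shrinking $V$, we get $\int h(y)\psi(y)\,dy=\int h(y)\psi(uy)\,dy$.
\end{proof}

\begin{lem}
\label{dichotomy}
If $\chi$ is not aperiodic, then it is factorizable.
\end{lem}

\begin{proof}
Consider the measures
$$N^{-D}\sum_{a\in F}\chi(a)\,\delta_{(a_{\mathrm{fin}},\,a_\infty/N)}$$
on $\A_F$. Without the factor $\chi(a)$ they converge vaguely to a Haar measure. Since $\chi$ is not aperiodic, some subsequence converges to a non-zero measure, which has a bounded density $\phi$. Haar measure is $F^\times$-invariant, so $\phi(bz)=\chi(b)\phi(z)$ for $b\in F^\times$. By Lemma~\ref{ergodic}, $\phi^n$ is constant, and we rescale so that $\phi^n=1$. By the same lemma, for $u\in F_v^\times$ the function $\phi(uz)/\phi(z)$ is a constant $\rho_v(u)$. This defines homomorphisms $\rho_v\colon F_v^\times\to\mu_n$.

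For every $S$ we can therefore write $\phi(z)=\phi^S(z)\prod_{v\in S}\rho_v(z_v)$, where $\phi^S$ depends only on the coordinates outside $S$. Put $I_S:=\int_{\OO^S}\phi^S$. By martingale convergence, $I_S\neq0$ for some $S$. For $S'\supset S$ we have
$$I_S=I_{S'}\prod_{v\in S'\setminus S}\int_{\OO_v}\rho_v,\qquad |I_{S'}|\le1.$$
The integral over $\OO_v$ vanishes if $\rho_v$ is ramified. Otherwise it equals $(\Nm v-1)/(\Nm v-\zeta)$, where $\zeta$ is the value of $\rho_v$ at a uniformizer. If $\zeta\neq1$, this has absolute value at most $1-c/\Nm v$, with $c>0$ depending only on $n$. Thus $\rho_v$ is unramified outside $S$, and $\sum_{\rho_v\ne1}1/\Nm v<\infty$.

By the Borel-Cantelli lemma, $\rho(z):=\prod_v\rho_v(z_v)$ is a finite product for almost all $z$. The quotient $\phi/\rho$ is invariant under every $F_v^\times$, so it is constant by martingale convergence. Hence $\chi(b)=\rho(bz)/\rho(z)=\prod_v\rho_v(b)$.
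\end{proof}

\begin{proof}[Proof of Theorem~\ref{Linear}]
After changing coordinates and multiplying the $\ell_i$ by an $n$th power, we may assume that they satisfy the hypotheses of Lemma~\ref{counting}. Let $\cX$ be the character group of $F^\times/G$, let $\cX_0$ be the subgroup of factorizable characters, and let $G_0\subset F^\times$ be the common kernel of $\cX_0$. Fix a factorization of each element of $\cX_0$. Let $\mathcal P$ be the set of finite places at which some local factor is non-trivial.

Choose a finite set $S$ containing the infinite places, the places at which we wish to approximate, the places at which a local factor ramifies, and the places dividing both coefficients of some $\ell_i$. Take it so large that
$$\sum_{v\in\mathcal P\setminus S}\frac1{\Nm v}<\frac1{2r}.$$
Multiplying the $z_v$ by $n$th powers, we may assume that $z_v\in\OO_v^2$ for finite $v\in S$. Let $\Omega_N$ be the set of $z\in\OO^2$ such that $z$ is congruent to $z_v$ modulo a fixed high power of $v$ for each finite $v\in S$, and $z/N$ lies in a fixed small box around $(z_v)_{v\mid\infty}$. This is a product set of size $\asymp N^{2D}$. Each of its elements has the required approximation property and satisfies $\ell_i(z)\in(F_v^\times)^n$ for all $v\in S$.

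For $v\notin S$, the proportion of $z\in\Omega_N$ with $v\mid\ell_i(z)$ tends to $1/\Nm v$. It is also $O(1/\Nm v)$ uniformly in $N$ and $v$. This is because $\ell_i(z)\neq0$, and an ideal $\p$ has $O(N^D/\Nm\p)$ non-zero elements of size $O(N)$. By dominated convergence, when $N$ is large at least half of the $z\in\Omega_N$ have no $\ell_i(z)$ divisible by any $v\in\mathcal P\setminus S$. For these $z$, all the $\ell_i(z)$ lie in $G_0$.

Finally, on $F^\times$ we have
$$1_G=\frac{1_{G_0}}{[G_0:G]}+\frac1{|\cX|}\sum_{\chi\notin\cX_0}\chi .$$
By Lemmas~\ref{counting} and~\ref{dichotomy}, the number of $z\in\Omega_N$ with all $\ell_i(z)\in G$ is at least $\frac12[G_0:G]^{-r}|\Omega_N|-o(N^{2D})$. This is positive for large $N$.
\end{proof}

\section{Abelian Covers and Tate-Shafarevich Groups}

In this section we prove Theorem~\ref{Vanishing}. From now on $K$ and its finite extensions are finitary, so their first cohomology groups with finite coefficients are finite.

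We use some standard facts about the fields $K_w$. Each is henselian, real closed or algebraically closed. Smooth morphisms are therefore open on $K_w$-points for the $w$-adic topology, and a smooth variety with a $K_w$-point has a Zariski dense set of them. For a number field $F$, a smooth variety has a point over the completion $F_v$ if and only if it has one over $F_v\cap\Qb$, and $K_w$ is the union of these fields for $F\subset K$. Finally, the places of $K$ above a given rational place form a compact space. Consequently, a smooth variety with points over all $K_w$ has points over all completions of some number field $F\subset K$; almost all places are accounted for by the Lang-Weil estimates. Similarly, a cohomology class with finite coefficients which vanishes over all $K_w$ comes from an everywhere locally trivial class over some $F$.

\begin{lem}
\label{cohomology}
Let $M$ be a finite $G_K$-module.
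\begin{enumerate}
\item[(a)] $H^1(K_w,M)=0$ for all but finitely many $w$, and the map $H^1(K,M)\to\prod_wH^1(K_w,M)$ is surjective.
\item[(b)] The map $H^2(K,M)\to\prod_wH^2(K_w,M)$ is injective.
\item[(c)] In a finite Galois extension $L/K$, all but finitely many places of $K$ split completely.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n$ kill $M$, and put $M':=\Hom(M,\mu_n)$. Let $F\subset K$ be any number field so large that $M$ is defined over $F$ and $\Gal(F(M')/F)=\Gal(K(M')/K)$. For every prime $p$, the group $F^\times/(F^\times)^p$ is infinite while $K^\times/(K^\times)^p$ is finite, so $F$ has an extension of degree $p$ in $K$. Iterating, we find $F\subset F'\subset K$ with $n\mid[F':F]$.

Suppose $\beta\in H^1(F',M')$ is trivial at almost all places. By Chebotarev's theorem, $\beta$ is inflated from $\Gal(F'(M')/F')=\Gal(F(M')/F)$. It is therefore a restriction from $F$, and
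\begin{equation}
\label{cores}
\cores_{F'/F}\beta=0.
\end{equation}

We now use Poitou-Tate duality \cite[Chapter~VIII, \S6]{NSW}, under which restriction is adjoint to corestriction. The group of everywhere locally trivial classes in $H^2(F,M)$ is dual to the corresponding subgroup of $H^1(F,M')$. By \eqref{cores}, it dies over $F'$. This proves (b).

Next, take classes in $H^1(K_w,M)$ for finitely many $w$. If $F$ is large, they come from local classes at distinct places of $F$. Restrict these to the set $T'$ of all places of $F'$ above the given ones. The resulting family comes from $H^1(F',M)$ if it is orthogonal to every $\beta\in H^1(F',M')$ which is trivial outside $T'$, and this holds by \eqref{cores}. So $H^1(K,M)$ surjects onto every finite product of groups $H^1(K_w,M)$. As it is finite, (a) follows.

For (c), a non-trivial decomposition group in $\Gal(L/K)$ contains a subgroup $U$ of prime order $p$. This gives a place of $L^U$ at which $H^1(\cdot,\Z/p\Z)$ is non-zero. By (a), there are finitely many such places for each $U$.
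\end{proof}

In particular, $\Br K\to\prod_w\Br K_w$ is injective.

\begin{lem}
\label{divisible}
For every abelian variety $A$ over $K$, the group $\Sha(K,A)$ is divisible.
\end{lem}

\begin{proof}
Let $\xi\in\Sha(K,A)$ and $n\geq1$. The image of $\xi$ in $H^2(K,A[n])$ vanishes by Lemma~\ref{cohomology}(b), so $\xi=n\eta$ with $\eta\in H^1(K,A)$. Each localization $\eta_w$ is killed by $n$, and so comes from $H^1(K_w,A[n])$. By Lemma~\ref{cohomology}(a), there is a class in $H^1(K,A[n])$ whose image $\alpha\in H^1(K,A)$ agrees with $\eta$ at every place. Then $\eta-\alpha\in\Sha(K,A)$ and $n(\eta-\alpha)=\xi$.
\end{proof}

A \emph{split cover} over $L$ is a smooth projective curve $Y$ with a faithful action, by $L$-automorphisms, of a finite abelian group $\Delta$, such that $Y/\Delta=\PP^1_L$. We require that the branch points be $L$-rational and that $L$ contain $\mu_n$, where $n$ is the exponent of $\Delta$.

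\begin{prop}
\label{split}
Let $Y$ be a split cover over a finitary field $L$, with $Y(L_w)\neq\emptyset$ for all $w$. Let $T$ be a finite set of places, and let $y_w\in Y(L_w)$ for $w\in T$. Then there is a point of $Y(L)$ whose image in $\PP^1$ is arbitrarily close to that of $y_w$ for each $w\in T$.
\end{prop}

\begin{proof}
By Lemma~\ref{cohomology}(a), we may assume that $L_w^\times=(L_w^\times)^n$ for $w\notin T$. We may also assume that the $y_w$ are unramified. Let $z_w\in L_w^2$ represent their images.

Let $\ell_1,\ldots,\ell_r$ be linear forms vanishing at the branch points. By Kummer theory, the cover is given by an element
$$\gamma=c+\sum_i\ell_i\otimes\delta_i,\qquad c\in L^\times\otimes\Delta,\quad \delta_i\in\Delta,\quad \sum_i\delta_i=0.$$
The fiber over an unramified point $z$ has a point over a field $L'$ exactly when $\gamma(z)=0$ in $L'^\times\otimes\Delta$. The $\delta_i$ generate $\Delta$, since $Y$ is geometrically connected.

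Let $R$ be the kernel of the surjection
$$L^\times/(L^\times)^n\to\prod_{w\in T}L_w^\times/(L_w^\times)^n,$$
and choose $c_i\in L^\times$ mapping to $(\ell_i(z_w))_w$. By right exactness of the tensor product, $c+\sum c_i\otimes\delta_i$ lies in the image of $R\otimes\Delta=\sum_iR\otimes\delta_i$. After modifying the $c_i$ by elements of $R$, we may assume that $c+\sum c_i\otimes\delta_i=0$.

The smooth variety defined by $\ell_i(z)=c_iu_i^n\neq0$ $(1\le i\le r)$ has points over every $L_w$. It therefore has points over all completions of a large enough number field $F\subset L$. We may assume that the $w\in T$ restrict to distinct places of $F$, and that the local points at these places lie over the $z_w$. Apply Theorem~\ref{Linear} to the forms $\ell_i/c_i$ and the group $G=F^\times\cap(L^\times)^n$. We obtain $z\in F^2$, projectively close to each $z_w$, with $\gamma(z)=c+\sum c_i\otimes\delta_i=0$.
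\end{proof}

\begin{lem}
\label{approximation}
Let $C$ be a split cover over a finitary field $L$, with a point $b\in C(L)$ fixed by $\Delta$. Let $J$ be its Jacobian. Then $J(L)$ is dense in $\prod_{w\in T}J(L_w)$ for every finite $T$.
\end{lem}

\begin{proof}
The group $J(L_w)$ is generated by the traces of classes $[y-b]$, where $y\in C(L'_{w'})$, the extension $L'/L$ is finite, and $w'\mid w$. It suffices to approximate an element which equals such a trace at one place $w$ and is $0$ at the other places of $T$.

Apply Proposition~\ref{split} over $L'$, with the point $y$ at $w'$ and the point $b$ at all other places above $T$. The resulting point $y'\in C(L')$ is close to $\delta y$ at $w'$, for some $\delta\in\Delta$, and close to $b$ at the other places. The trace of $[\delta^{-1}y'-b]$ is the desired element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Vanishing}]
Let $C\to\PP^1$ be a cyclic cover over $\Qb$ of degree $n=p^k>1$, with group $\langle g\rangle$ and Jacobian $J$. Put $P:=J/\Phi_n(g)J$, where $\Phi_n$ is the cyclotomic polynomial. Then $g$ acts on $P$ as a primitive $n$th root of unity $\zeta$. The endomorphism $\pi:=1-\zeta$ is an isogeny, and $p$ is a unit multiple of a power of $\pi$.

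The Jacobian of an abelian cover of $p$-power degree is isogenous to the product of the varieties $P$ attached to its cyclic quotients. So over a finite extension $L/K$, some non-zero multiple of the identity of $A$ factors through a product of such varieties. Suppose we know that
\begin{equation}
\label{Prym}
\Sha(L,P)[p^\infty]=0
\end{equation}
for each of them when $L$ is large enough. Then restriction and corestriction show that $\Sha(K,A)[p^\infty]$ has finite exponent, and it vanishes by Lemma~\ref{divisible}.

It remains to prove \eqref{Prym}. The inertia groups generate $\langle g\rangle$, which is cyclic of prime power order, so $g$ has a fixed point $b\in C$. Take $L$ so large that $C$ is a split cover over $L$, the point $b$ is rational, and every point of $P[\pi]$ lifts to $J(L)$. Let $\iota\colon C\to P$ be the $g$-equivariant map induced by $y\mapsto[y-b]$.

A \emph{$\pi^m$-covering} is a torsor $X$ under $P$ together with a morphism $\varphi\colon X\to P$ satisfying $\varphi(x+Q)=\varphi(x)+\pi^mQ$.

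\begin{claim*}
If $\varphi\colon X\to P$ is a $\pi^m$-covering and $\varphi^{-1}(0)$ has a point $x_w$ over every $L_w$, then $X(L)\ne\emptyset$.
\end{claim*}

We use induction on $m$, the case $m=0$ being trivial. The quotient $X_1:=X/P[\pi^{m-1}]$ is a $\pi$-covering of $P$. Let $x_w'\in X_1(L_w)$ be the image of $x_w$. Since $X_1$ is the twist of $P$ by a torsor under $P[\pi]$, and $g$ fixes $P[\pi]$ pointwise, $g$ acts on $X_1$ compatibly with its action on $P$. Thus $\langle g\rangle\times P[\pi]$ acts on
$$Y:=C\times_PX_1,$$
with quotient $\PP^1$. The curve $Y$ is geometrically connected, because $J\to P$ has connected kernel. It is \'etale over $C$, and so is a split cover. It has the local points $(b,x_w')$.

Let $T$ be a finite set containing all $w$ with $H^1(L_w,P[\pi^{m-1}])\neq0$. Proposition~\ref{split} gives a point of $Y(L)$ whose image in $C$ is close to $b$ at each $w\in T$. Its image $x\in X_1(L)$ is then close to $x_w'+t_w$ for some $t_w\in P[\pi]$. By Lemma~\ref{approximation}, there exists $Q\in P(L)$ close to $t_w$ at each $w\in T$.

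The image of $X(L_w)$ in $X_1(L_w)$ is open, so it contains $x-Q$ for $w\in T$. It also does so for $w\notin T$, by the choice of $T$. Taking $x-Q$ as origin identifies $X_1$ with $P$. This makes $X\to X_1$ a $\pi^{m-1}$-covering which satisfies the hypothesis of the claim, and the claim follows.

Now let $X$ represent an element of $\Sha(L,P)[p^\infty]$. Choose a $\pi^m$-covering map $\varphi\colon X\to P$ and points $x_w\in X(L_w)$. Put $a:=n/p$. The endomorphism $g^a-1$ of $J$ kills $\Phi_n(g)J$, and so defines a map $P\to J$. Its composite with $J\to P$ is $\zeta^a-1$, a unit multiple of $\pi^a$. Hence $\pi^a\varphi(x_w)$ lifts to $J(L_w)$. By Lemma~\ref{approximation}, there exists $Q\in P(L)$ such that
$$\pi^a\varphi(x_w)-Q\in\pi^{m+a}P(L_w)$$
at the finitely many places where $H^1(L_w,P[\pi^{m+a}])\ne0$. The $\pi^{m+a}$-covering map $\pi^a\varphi-Q$ then satisfies the hypothesis of the claim. So $X(L)\neq\emptyset$, which proves \eqref{Prym}.
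\end{proof}

\section{Points and Zero-Cycles}

We begin with curves of genus one.

\begin{lem}
\label{elliptic}
Every elliptic curve has type $2$ and type $3$.
\end{lem}

\begin{proof}
An elliptic curve is a double cover of $\PP^1$, so it has type $2$. Let $t$ be a point of order $3$, and let $f$ be a function with divisor $3(t)-3(0)$. By Riemann-Hurwitz, apart from $0$ and $\infty$ the map $f$ has either one totally ramified branch point or two simple branch points. In the first case $f$ is a cyclic triple cover. In the second, its Galois closure is an $S_3$-cover whose quotient by $A_3$ is a double cover of $\PP^1$ with two branch points. This quotient has genus $0$, so the Galois closure is a cyclic triple cover of a line, and it dominates the elliptic curve.
\end{proof}

\begin{prop}
\label{fibration}
Let $K$ be finitary, let $V$ be a non-empty open subset of $\PP^m_K$ with $m\geq0$, and let $U\to V$ be a smooth projective family of geometrically connected curves of genus at most one. Suppose that the generic fiber has an effective divisor of degree $d=2^a3^b$. If $U(K_w)\neq\emptyset$ for all $w$, then $U(K)$ is Zariski dense.
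\end{prop}

\begin{proof}
Shrinking $V$, we may assume that every fiber has an effective divisor of degree $d$. The compositum of all extensions of $K$ of degree at most $d$ is finite over $K$. By Lemma~\ref{cohomology}(c), it splits completely outside a finite set $T$ of places, which we take to be non-empty. Every fiber over $V(K)$ has points over $K_w$ for $w\notin T$. For $w\in T$, the image of $U(K_w)$ in $V(K_w)$ is non-empty and open. By weak approximation, there is a Zariski dense set of points of $V(K)$ whose fibers have points over all $K_w$.

It suffices to show that each such fiber $X$ has infinitely many $K$-points. In genus zero this follows from the injectivity of $\Br K\to\prod_w\Br K_w$. In genus one, $X$ defines an element of $\Sha(K,J)[d]$, where $J$ is its Jacobian. This element vanishes by Theorem~\ref{Vanishing} and Lemma~\ref{elliptic}.

That $J(K)$ is infinite is known by \cite{IL2}, and it can also be seen as follows. Choose a finite extension $L/K$ over which $J$ is a split double cover, and fix a place $w$ of $K$. By Lemma~\ref{approximation}, $J(L)$ is dense in $\prod_{w'\mid w}J(L_{w'})$. Taking traces, we see that the closure of $J(K)$ in $J(K_w)$ contains the infinite group $[L:K]J(K_w)$.
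\end{proof}

\begin{proof}[Proof of Theorem~\ref{Points}]
Clearly (3) implies (2). As observed in \cite{BL}, (2) implies (1) because the absolute Galois group of a local field of characteristic zero is finitely generated \cite[Theorem~7.4.1]{NSW}, so that $E_v\cap\Qb$ is finitary. Condition (1) gives $X(K_w)\neq\emptyset$ for every place $w$ of a finitary field $K\supset E$. We show that this makes $X(K)$ dense.

In case (a), the period and index of $X$ have the same prime factors, and Proposition~\ref{fibration} applies with $m=0$.

In case (c), project a cubic hypersurface from a general line, or an intersection of two quadrics from a general plane. The generic fiber is a smooth genus one curve of degree $3$ or $4$, so Proposition~\ref{fibration} applies to a variety birational to $X$.

In case (b), by \cite{Is} we may assume that $X_K$ is either a conic bundle over a curve of genus zero or a del Pezzo surface. In the first case the base has points over all $K_w$, so it is $\PP^1_K$, and Proposition~\ref{fibration} applies. A del Pezzo surface of degree $5$ or $7$ is rational over its ground field \cite{VA}. Any other degree $d\le9$ has the form $2^a3^b$. A general anticanonical pencil has a smooth generic member of genus one and a base locus of degree $d$, so Proposition~\ref{fibration} applies again.
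\end{proof}

We turn to Theorem~\ref{Cycles}. Its ``if'' direction again follows by taking $K=E_v\cap\Qb$. The other direction follows from the next two propositions. We say that a $K$-scheme is \emph{locally of index one} if it has a zero-cycle of degree one over every $K_w$.

\begin{prop}
\label{covers}
Let $K$ be finitary, and let $X$ be a smooth projective curve over $K$ with a morphism to $\PP^1_K$ which becomes an abelian Galois cover over $\Qb$. If $X$ is locally of index one, then it has a divisor of degree one.
\end{prop}

\begin{proof}
Fix a prime $p$. The prime-to-$p$ part of the geometric covering group is stable under $G_K$, so the quotient $X_p$ of $X$ by it is defined over $K$. The curve $X_p$ is locally of index one, and it has a divisor of $p$-power degree. Thus $\Pic^1X_p$ defines an element of $\Sha(K,\Pic^0X_p)[p^\infty]$. By Theorem~\ref{Vanishing}, there is a $K$-rational divisor class of degree one on $X_p$.

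The obstruction to representing this class by a divisor lies in the kernel of $\Br K\to\Br X_p$. It vanishes over each $K_w$, and hence over $K$. Pulling the divisor back, we get a divisor on $X$ of degree prime to $p$. Since $p$ was arbitrary, the proposition follows.
\end{proof}

For rationally connected varieties, we will construct curves of this kind which map to $X$. The method is the smoothing of combs over ample fields, due to Koll\'ar \cite{K2}, with the smoothing chosen to be an abelian cover. Recall that a field $k$ is \emph{ample} if every smooth $k$-variety with a $k$-point has a Zariski dense set of them. A field whose absolute Galois group is pro-$p$ is ample \cite{CT,Ja}.

\begin{lem}
\label{comb}
Let $k$ be a field of characteristic zero with $G_k$ pro-$p$. Let $X$ be a smooth projective rationally connected variety over $k$, and let $Z\subset X$ be a non-empty reduced finite subscheme. Then there is a smooth projective curve $B$ over $k$, together with morphisms $Z\to B$, $B\to X$ and $B\to\PP^1$, the last of which becomes an abelian Galois cover over $\bar k$.
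\end{lem}

\begin{proof}
We may assume that $\dim X>0$. In the permutation module $\F_p[Z(\bar k)]$, let $M$ and $\cT$ be the sets of elements with coefficient sum $0$ and $1$ respectively. We regard $\cT$ as a finite $k$-scheme. It is a torsor under $M$, and it contains $Z$. The stabilizer of an element of $\cT$ fixes a point of $Z(\bar k)$; otherwise all its orbits would have size divisible by $p$, and the coefficient sum would be $0$. Hence there is a $k$-morphism $e\colon\cT\to X$.

Choose $x_0\in X(\bar k)$ outside the image of $e$. For each $\tau\in\cT(\bar k)$, choose $g_\tau\colon\PP^1_{\bar k}\to X_{\bar k}$ with $g_\tau^*T_X$ ample, $g_\tau(\infty)=e(\tau)$ and $g_\tau(0)=x_0$ \cite[IV.3.9]{K1}. Let $L=k(\theta)$ be a finite Galois extension which splits $Z$ and over which all the $g_\tau$ are defined.

\emph{The family of covers.} Let $\mathcal S$ be the blow-up of $\PP^1_x\times\A^1_t$ at the closed point $(x,t)=(\theta,0)$. Its fiber $\mathcal S_0$ over $t=0$ is a comb. The handle is $\PP^1_k$, and the exceptional curve is $\PP^1_L$, with coordinate $s=(x-\theta)/t$. They meet at $s=\infty$.

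Let $m_1,\ldots,m_r$ be an $\F_p$-basis of $M$, and put
$$\beta_j:=\frac{x-\theta-jt^2}{x-\theta}\in L(x,t).$$
Let $\mathcal S^\circ\subset\mathcal S$ be the complement of the strict transforms of the curves $x=\theta+jt^2$, $0\le j\le r$, and their conjugates. It contains all of $\mathcal S_0$ except the point $s=0$. The $\beta_j$ are units on $\mathcal S^\circ_L$. They are equal to $1$ along $t=0$ and along $x=\infty$. Since $\mu_p\subset k$, we can form the class
$$[\cT]+\sum_{j=1}^r\cores_{L/k}(\beta_j\otimes m_j)\in H^1(\mathcal S^\circ,M).$$
Let $\cB$ be the normalization of $\mathcal S$ in the corresponding torsor. It is a flat projective family of curves over $\A^1_t$.

For general $t$, the fiber $B_t$ is smooth and is geometrically an $M$-cover of $\PP^1$. It is geometrically connected, because $m_j$ generates the inertia group over $\theta+jt^2$. Its fiber over $x=\infty$ is $\cT$, so there is a morphism $Z\to B_t$.

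\emph{The map on the special fiber.} The fiber $B_0$ is a generically reduced Cartier divisor on a normal surface, so it is reduced. It agrees with $\cT\times\mathcal S_0$ away from $s=0$. Normalizing above that point gives a finite morphism
$$\nu\colon\cT\times\mathcal S_0\to B_0.$$
Let $D$ be the divisor $s=0$ on $\cT\times\mathcal S_0$, and choose $c\geq1$ such that $\nu_*\OO(-cD)\subset\OO_{B_0}$.

Define $f'\colon\cT\times\mathcal S_0\to X$ as follows. On the product of $\cT$ with the handle, it is the projection to $\cT$ followed by $e$. The product of $\cT$ with the exceptional curve is a disjoint union of copies of $\PP^1_L$ indexed by $\tau\in\cT(L)$. On the copy indexed by $\tau$, put $f'(s):=g_\tau(s^c)$. These definitions agree at $s=\infty$. On $cD$, the map $f'$ is constant, equal to the $L$-point $x_0$. It therefore descends to a morphism $f\colon B_0\to X$.

The group $H^1(B_0,f^*T_X)$ is a quotient of $H^1(\cT\times\mathcal S_0,f'^*T_X(-cD))$. The bundle $f'^*T_X(-cD)$ is trivial on each handle. On each tooth it is a sum of line bundles of non-negative degree, and each tooth meets the handles in one point. Thus both groups vanish.

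\emph{Deformation.} It follows that the relative scheme of morphisms $\Hom_{\A^1}(\cB,X\times\A^1)$ is smooth over $\A^1$ at the $k$-point $[f]$ \cite[II.1.7]{K1}. Since $k$ is ample, it has $k$-points lying over infinitely many $t\in k$. For a general such $t$, take $B=B_t$.
\end{proof}

\begin{prop}
\label{RC}
Let $K$ be finitary, and let $X$ be a smooth projective rationally connected variety over $K$. If $X$ is locally of index one, then it has a zero-cycle of degree one.
\end{prop}

\begin{proof}
Choose a closed point of $X$. By Lemma~\ref{cohomology}(c), it splits completely over all but finitely many $K_w$. For each remaining $w$, adjoin the closed points of $X$ lying under the support of a zero-cycle of degree one on $X_{K_w}$. This gives a reduced finite subscheme $Z\subset X$ which is locally of index one.

Fix a prime $p$, and apply Lemma~\ref{comb} over the fixed field of a Sylow pro-$p$ subgroup of $G_K$. The curve $B$ and the three morphisms are defined over a finite extension $K'/K$ of degree prime to $p$. Since $Z_{K'}$ maps to $B$, the curve $B$ is locally of index one. By Proposition~\ref{covers}, it has a divisor of degree one over $K'$. Pushing this forward gives a zero-cycle of degree $[K':K]$ on $X$. Since $p$ was arbitrary, the proposition follows.
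\end{proof}

This completes the proof of Theorem~\ref{Cycles}.

\begin{cor}
\label{pro-p}
Let $X$ be as in Theorem~\ref{Cycles}, with $X(E_v)\ne\emptyset$ for all $v$. If $E\subset K\subset\Qb$ and $G_K$ is a finitely generated pro-$p$ group, then $X(K)$ is Zariski dense.
\end{cor}

\begin{proof}
A zero-cycle of degree one on $X_K$ involves a closed point of degree prime to $p$. Such a point is $K$-rational, and $K$ is ample.
\end{proof}

The restriction on the period in Theorem~\ref{Points} comes only from Lemma~\ref{elliptic}. We see no reason for a general elliptic curve to have type $p$ when $p\ge5$, so the following case of the question of Bourgain and Larsen seems to need a different source of points.

\begin{quest}
Let $A$ be an elliptic curve over a finitary field $K$, and let $p\ge5$. Is $\Sha(K,A)[p^\infty]$ always zero?
\end{quest}

\begin{thebibliography}{NSW}

\bibitem[BL]{BL} J. Bourgain and M. Larsen, A finitary Hasse principle for diagonal curves, arXiv:1404.2849.

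\bibitem[CW]{CW} M. \c{C}iperiani and A. Wiles, Solvable points on genus one curves, \emph{Duke Math. J.} \textbf{142} (2008), 381--464.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, Rational connectedness and Galois covers of the projective line, \emph{Ann. of Math.} \textbf{151} (2000), 359--373.

\bibitem[FH]{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications, \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 67--157.

\bibitem[FJ]{FJ} M. Fried and M. Jarden, \emph{Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem[IL1]{IL1} B.-H. Im and M. Larsen, Some applications of the Hales-Jewett theorem to field arithmetic, \emph{Israel J. Math.} \textbf{198} (2013), 35--47.

\bibitem[IL2]{IL2} B.-H. Im and M. Larsen, Virtual freeness for abelian varieties over boundedly generated fields, arXiv:2510.00750.

\bibitem[Is]{Is} V. A. Iskovskikh, Minimal models of rational surfaces over arbitrary fields, \emph{Math. USSR Izv.} \textbf{14} (1980), 17--39.

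\bibitem[Ja]{Ja} M. Jarden, On ample fields, \emph{Arch. Math.} \textbf{80} (2003), 475--477.

\bibitem[JK]{JK} M. Junker and J. Koenigsmann, Schlanke K\"orper (slim fields), \emph{J. Symbolic Logic} \textbf{75} (2010), 481--500.

\bibitem[K1]{K1} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[K2]{K2} J. Koll\'ar, Rationally connected varieties over local fields, \emph{Ann. of Math.} \textbf{150} (1999), 357--367.

\bibitem[La]{La} S. Lang, \emph{Algebraic Number Theory}, 2nd ed., Springer, 1994.

\bibitem[Ne]{Ne} S. Neshveyev, Von Neumann algebras arising from Bost-Connes type systems, \emph{Int. Math. Res. Not.} (2011), 217--236.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[Su]{Sun} W. Sun, Sarnak's conjecture for nilsequences on arbitrary number fields and applications, \emph{Adv. Math.} \textbf{415} (2023), Paper No. 108883.

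\bibitem[VA]{VA} A. V\'arilly-Alvarado, Arithmetic of del Pezzo surfaces, in \emph{Birational Geometry, Rational Curves, and Arithmetic}, Springer, 2013, 293--319.

\end{thebibliography}

\end{document}
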